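# A minimal Turing degree with no strong minimal cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yates asked whether every minimal Turing degree has a strong minimal cover. We show that the answer is no: there is a hyperimmune-free minimal degree with the cupping property.

## 1. Introduction

A degree $\mathbf b$ is a *strong minimal cover* of $\mathbf a$ if the degrees strictly below $\mathbf b$ are exactly the degrees $\le\mathbf a$. A degree $\mathbf a$ has the *cupping property* if for every $\mathbf b>\mathbf a$ there is $\mathbf c<\mathbf b$ with $\mathbf a\vee\mathbf c=\mathbf b$. Such a degree has no strong minimal cover. The following is a long-standing problem of degree theory; see [L1, Question 1.1].

**Question (Yates).** Does every minimal degree have a strong minimal cover?

### Previous results

Strong minimal covers exist for:

- all c.e. traceable degrees (Ishmukhametov [I]);
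- all hyperimmune-free degrees that are not fixed-point-free (Lewis [L1]);
- all 2-random degrees (Barmpalias and Lewis [BL]).

In the other direction, the cupping property holds for array noncomputable degrees (Downey, Jockusch and Stob [DJS]) and for PA degrees (Kučera; see [L1]). So some hyperimmune-free degrees have no strong minimal cover. However, no degree in either class is minimal.

Bushy-tree forcing has produced minimal degrees that are fixed-point-free (Kumabe and Lewis [KL]) and, recently, of effective Hausdorff dimension one (Liu [Liu]). To my knowledge, Yates's question has remained open.

### The new result

**Theorem 1.** There is a computably bounded tree $A$, in which every vertex has exactly two children, such that:

1. $A$ has minimal and hyperimmune-free Turing degree;
2. for each Turing functional $\Psi$, only finitely many paths $\xi$ of $A$ satisfy $\Psi^\xi=A$, and all of these paths are computable from $A$.

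**Corollary 2.** There is a hyperimmune-free minimal degree with the cupping property. In particular, Yates's question has a negative answer.

*Proof.* Let $B>_TA$. Let $\xi$ be the path that takes the first or second child at level $n$ according to $B(n)$. Then $\xi\oplus A\equiv_TB$, so $\xi\not\le_TA$. By (2), $\xi\not\ge_TA$. Hence $\xi<_TB$. ∎

The exceptional paths in (2) cannot be eliminated. Lewis [L2] proved that every noncomputable perfect tree computes one of its noncomputable paths. If the tree has minimal degree, that path computes the tree.

### Method and credit

One motivation is the construction by Marks, Rossegger and Slaman [MRS] of antichains of full Hausdorff dimension. They impose constraints sparsely, so that a tree stays large. They then diagonalize by changing the constraints outside a cone, which leaves the cone itself unaffected.

Both parts of this idea have loose analogues here. Lemma 5 imposes an arbitrary constraint in just one of many possible intervals of levels, without destroying largeness. Lemma 7 changes the constraints one cone at a time. Together they ensure that every noncomputable set below $A$ computes infinitely many vertices of $A$.

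Using colourings of a wide tree to control the paths of a binary subtree comes from Lewis's proof of Kučera's theorem [L1]. Big and small sets are as in bushy-tree forcing [KL, KM]. Lemma 6 resembles halving in creature forcing [RS], and Lemma 7 resembles the ultrafilter proof of Arrow's theorem [KS]. The proof below assumes only basic computability theory.

## 2. The space of trees

Put $\kappa_j=2^{2^j}$, so that $\kappa_{j+1}=\kappa_j^2\ge2\kappa_j$.

We define finite sets $V_n$ of *vertices* and $Q_n$ of *histories* of level $n$. A vertex of level $n$ is a string of length $n$. A history of level $n$ is a full binary tree of height $n$ with leaves in $V_n$.

Let $V_0$ consist of the empty string, and $Q_0$ of the one-vertex tree. Given $V_n$ and $Q_n$, put
$$v_n=|V_n|,\qquad h_n=|Q_n|,\qquad w_n=2^{h_n}\big((v_n+1)h_n+1\big),\qquad b_n=\kappa_{nw_n}.$$
Let the alphabet $\Sigma_n$ be the set of binary words of length $h_nb_n$. List $Q_n$ as $q_0,\dots,q_{h_n-1}$. Two distinct letters of $\Sigma_n$ have *label* $q_i$ if the first position at which they differ is congruent to $i$ modulo $h_n$.

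Let $V_{n+1}=\{xa:x\in V_n,\ a\in\Sigma_n\}$. A member of $Q_{n+1}$ is obtained from some $q\in Q_n$ by giving each leaf $x$ two children $xa,xa'$ such that $a,a'$ have label $q$. Different leaves may use different pairs. Note that $w_n\ge2$ and that $w_n$ is nondecreasing.

Let $\mathbb T$ be the space of infinite trees $A$ whose truncations $A{\restriction}n$ are all histories. As an oracle, $A$ is the function $n\mapsto A{\restriction}n$. The labels ensure that
$$\text{two siblings of level }n+1\text{ in }A\text{ computably determine }A{\restriction}n.\tag{1}$$

Paths of these trees lie in $\mathbb X=\prod_n\Sigma_n$. We write $[q]$, $[W]$ and $[x]$ for the clopen sets determined by a history, a set of histories and a vertex.

Both spaces are effectively compact. In particular, emptiness of a $\Pi^0_1$ class is a c.e. property. If a $\{0,1\}$-valued functional $\Phi$ is total on a $\Pi^0_1$ class $P$, then $\Phi(P\cap C)$ is a $\Pi^0_1$ class, uniformly in the clopen set $C$.

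## 3. Conditions

A *family* on a finite set is a collection of subsets that contains $\emptyset$ and is closed under taking subsets. For a family $\mathcal A$, let $k\mathcal A$ be the family of unions of $k$ members of $\mathcal A$.

### Frames

A *frame* consists of the following computable data.

- An infinite set of levels, called *checkpoints*. The checkpoint after $n$ is $n^+$. The *successors* of a vertex $x$ or history $q$ of level $n$ are its extensions of level $n^+$. They form the sets $S(x)$ and $S(q)$.
- A nondecreasing unbounded function $g$ from the checkpoints to $\omega$.
- A division of the leaves of each history at a checkpoint into *free* and *marked* leaves. If $r\in S(q)$, every leaf of $r$ above a free leaf of $q$ must be free.
- Families $\mathcal I_x$ on $S(x)$ and $\mathcal J_q$ on $S(q)$, for all vertices and histories at checkpoints.

At each checkpoint $n$, with $K=\kappa_{g(n)w_n}$, we require:

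**(F1)** $S(x)\notin K\mathcal I_x$ for every $x\in V_n$.

**(F2)** Let $q\in Q_n$. For each free leaf $x$ of $q$, choose $X_x\subseteq S(x)$ with $X_x\notin\mathcal I_x$. Then the *box*
$$\{r\in S(q):\text{for each free leaf }x\text{ of }q,\text{ all leaves of }r\text{ above }x\text{ lie in }X_x\}$$
is not in $K\mathcal J_q$.

In particular, $S(q)\notin2\mathcal J_q$. Informally, (F2) lets us steer all free cones into prescribed large sets at once.

A *subframe* is a frame that uses a subset of the checkpoints and has the same free leaves there. Its other data may differ.

### Big and small sets

Let $W\subseteq Q_N$, where $N$ is a checkpoint. We define "$W$ is *$\mathcal J$-big above* $q$" by downward recursion on checkpoints. At level $N$ it means $q\in W$. At a lower checkpoint it means
$$\{r\in S(q):W\text{ is }\mathcal J\text{-big above }r\}\notin\mathcal J_q.$$
*Small* means not big.

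Since $\emptyset\in\mathcal J_q$ and $S(q)\notin\mathcal J_q$, bigness depends only on the clopen set $[W]$. An open set is big above $q$ if some clopen subset is. By finite branching, open sets satisfy the same recursion. Induction on levels gives:

**(B1)** A union of $k$ sets that are $\mathcal J$-small above $q$ is $k\mathcal J$-small above $q$.

**(B2)** If $W$ is big above $q$ and an open set $O$ is big above every $r\in W$, then $O\cap[W]$ is big above $q$.

We define $\mathcal I$-bigness of open subsets of $\mathbb X$ above vertices in the same way.

### Positive classes

A $\Pi^0_1$ class $P\subseteq\mathbb T$ is *positive* for a frame if there is a nonempty set $R$ of histories at checkpoints such that
$$P\cap[q]\ne\emptyset\quad\text{and}\quad S(q)\setminus R\in\mathcal J_q\qquad\text{for all }q\in R.$$
The *witness* $R$ need not be computable. We use the following consequences of the definition.

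- Every box at a member of $R$ meets $R$. So each member of $R$ has a successor in $R$.
- If $A{\restriction}n\in R$ for infinitely many $n$, then $A\in P$, since $P$ is closed.
- For a checkpoint $N$, the set $Q_N\setminus R$ is small above each $q\in R$ of level at most $N$.
- If the complement of a $\Pi^0_1$ class is small above some history, then the class is positive. The set of all such histories is a witness.

### The forcing

A *condition* is a $\Pi^0_1$ class $P$ together with a finite list of functionals $\pi_1,\dots,\pi_t$. We require that $P$ be positive for some frame such that, for every $A\in P$:

- each $\pi_i^A$ is a path of $A$ that computes $A$;
- at each checkpoint $n$, the marked leaves of $A{\restriction}n$ are exactly the vertices $\pi_i^A{\restriction}n$.

Whenever a condition is given, we fix such a frame. A *refinement* is a condition $P'\subseteq P$ with the same list. Any $\Pi^0_1$ subclass of $P$ that is positive for a subframe is a refinement.

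**The class $\mathbb T$ with the empty list is a condition.** Let every level be a checkpoint, let every leaf be free, and put $g(n)=n$ and $\mathcal J_q=\{\emptyset\}$. For $x\in V_n$, let $\mathcal I_x$ consist of the sets of size at most $2^{(h_n-1)b_n}$. Then (F1) holds because $2^{b_n}>b_n$.

Suppose a set of letters contains no pair with label $q_i$. Within that set, each bit in a position congruent to $i$ is determined by the preceding bits, as in the trees of [MRS]. So the set has size at most $2^{(h_n-1)b_n}$. Hence every box is nonempty, which is (F2).

### Enlarging the small sets

Fix a frame and a checkpoint $n$ with $g(n)\ge1$. Put $k=\kappa_{(g(n)-1)w_n}$. For $q$ at a checkpoint $\ge n$, let $\mathcal J^{(n)}_q$ consist of those $M\subseteq S(q)$ for which there are sets $Y_x\in k\mathcal I_x$, one for each free leaf $x$, with
$$\Big\{r\in M:r\text{ has no leaf in }\bigcup_xY_x\Big\}\in k\mathcal J_q.$$

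**Lemma 3.** The families $\mathcal J^{(n)}$ are the history families of a subframe that uses all checkpoints $\ge n$.

*Proof.* Replace $g$ by $g-1$. At a checkpoint $m\ge n$, put $L=\kappa_{(g(m)-1)w_m}$. Then $k\le L$ and $L^4\le\kappa_{g(m)w_m}$. Use $L^3\mathcal I_x$ as the new vertex families. Condition (F1) follows.

Suppose a box given by sets $X_x\notin L^3\mathcal I_x$ is a union of $L$ members of $\mathcal J_q^{(n)}$. Remove from each $X_x$ the $L$ corresponding sets $Y_x$. What remains is not in $\mathcal I_x$, since $Lk+1\le L^3$. The resulting box of the old frame lies in $Lk\mathcal J_q$, contradicting (F2). ∎

## 4. Dense sets

Fix a frame and checkpoints $n<N$. A *system* $\mathcal A$ assigns to each $x\in V_n$ a family $\mathcal A_x$ on the set $D_x$ of level-$N$ extensions of $x$. It has *rank $j$* if $D_x\notin\kappa_j\mathcal A_x$ for all $x$. It then also has every smaller rank. Inclusion between systems is coordinatewise.

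An *$\mathcal A$-box at* $q\in Q_n$ is defined as in (F2), using level-$N$ extensions and sets $X_x\notin\mathcal A_x$.

For each $q\in Q_n$, let $\mathcal N_q$ be a family on the level-$N$ extensions of $q$. Unless otherwise stated, it consists of the sets that are $\mathcal J$-small above $q$. For $W\subseteq Q_N$, write
$$\mathcal A\Vdash^q_jW\quad\iff\quad W\cap H\notin\kappa_j\mathcal N_q\text{ for every }\mathcal A\text{-box }H\text{ at }q.$$
This relation persists when we enlarge $\mathcal A$, enlarge $W$ or decrease $j$. It depends on $\mathcal A_x$ only for leaves $x$ of $q$.

We call $W$ *$j$-dense* (via $\mathcal A$) if $\mathcal A$ has rank $j$ and $\mathcal A\Vdash^q_jW$ for all $q\in Q_n$. Whether $W$ is $j$-dense via some system is decidable.

**Lemma 4 (Fusion).** Let $P$ be positive, and let $\Theta(i,n,N,W)$ be a c.e. relation. Suppose that for every $i$ and every checkpoint $n$ with $g(n)\ge2$, there are a checkpoint $N>n$ and a $(g(n)-2)w_n$-dense set $W\subseteq Q_N$ with $\Theta(i,n,N,W)$.

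Then there are computable sequences $n_0<n_1<\cdots$ and $(W_i)$ with $\Theta(i,n_i,n_{i+1},W_i)$, such that $P\cap\bigcap_i[W_i]$ is positive for a subframe with checkpoints $n_i$.

*Proof.* Let $R$ be a witness for $P$. Choose $n_0$ with $g(n_0)\ge2$ and $R\cap Q_{n_0}\neq\emptyset$. Find $n_{i+1}$, $W_i$ and a witnessing system by search. Use these systems as the vertex families, replace $g$ by $g-2$, and for $q\in Q_{n_i}$ put
$$\mathcal J'_q=\{M:M\cap W_i\text{ is }\mathcal J\text{-small above }q\}.$$
Density gives (F1) and (F2).

Let $R'$ consist of those $r\in R$, of some level $n_i$, such that $r{\restriction}n_{l+1}\in W_l$ for all $l<i$. For $q\in R'$, the new successors outside $R'$ form a set in $\mathcal J'_q$, because $Q_{n_{i+1}}\setminus R$ is small above $q$. So $q$ extends through $R'$ to a tree in $P\cap\bigcap_i[W_i]$. Thus $R'$ is a witness. ∎

The next lemma says that a requirement that can be met in any one of many intervals of levels can be met without losing the ability to steer.

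**Lemma 5 (Sparse constraints).** Let $g(n)\ge1$, and put $j=(g(n)-1)w_n$, $k=\kappa_j$ and $s=kv_n$. Let $n=m_0<\dots<m_s\le N$ be checkpoints. There is a system $\mathcal A$ with the following property.

Suppose $W\subseteq Q_N$ and, for each $e<s$, some $C_e\subseteq Q_{m_{e+1}}$ with $[C_e]\subseteq[W]$ is $\mathcal J^{(n)}$-big above every history of level $m_e$. Then $W$ is $j$-dense via $\mathcal A$.

In particular, $Q_N$ is $j$-dense.

*Proof.* Call the interval $[m_e,m_{e+1})$ *slot $e$*. For $X\subseteq V_N$, define "$X$ is *$e$-reachable* from $y$" by downward recursion on checkpoints.

- At level $N$, it means $y\in X$.
- At a lower checkpoint outside slot $e$, it means that the successors from which $X$ is $e$-reachable form a set outside $\mathcal I_y$.
- At a checkpoint in slot $e$, it means that the successors from which $X$ is not $e$-reachable form a set in $k\mathcal I_y$.

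Put $X\subseteq D_x$ in $\mathcal A_x$ if there are at least $k$ values of $e$ for which $X$ is not $e$-reachable from $x$. Reachability is monotone in $X$, and $\emptyset$ is never reachable, by (F1). So $\mathcal A_x$ is a family.

*Rank.* Let $X_1,\dots,X_k\in\mathcal A_x$. Choose distinct $e_1,\dots,e_k$ such that $X_i$ is not $e_i$-reachable from $x$. We walk upward from $x$, preserving these $k$ failures.

At a vertex $y$, at most one of the chosen slots contains the current level. If slot $e_i$ does, let $Y$ be the set of successors from which $X_i$ is not $e_i$-reachable. If none does, let $Y=S(y)$. In both cases $Y\notin k\mathcal I_y$. Each remaining index excludes only a set in $\mathcal I_y$, so some successor preserves all the failures.

The walk ends in $D_x\setminus\bigcup_iX_i$. Hence $\mathcal A$ has rank $j$.

*Density.* Let $H$ be an $\mathcal A$-box at $q$, given by sets $X_x$. Each $X_x$ fails to be reachable from $x$ for fewer than $k$ slots. Since $s=kv_n$, there is one $e$ such that $X=\bigcup_xX_x$ is $e$-reachable from every free leaf of $q$.

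Call an extension $r$ of $q$, at a checkpoint $\le N$, *good* if:

(a) $X$ is $e$-reachable from every leaf of $r$ above a free leaf of $q$;

(b) if $r$ has level at least $m_e$, then $[C_e]$ is $\mathcal J^{(n)}$-big above $r$.

The history $q$ is good, and every good history of level $N$ lies in $W\cap H$. We claim that the good successors of a good $r$ of level below $N$ form a set outside $k\mathcal J_r$. Note that the leaves mentioned in (a) are free in $r$.

Outside slot $e$, all successors satisfy (b), and those satisfying (a) contain a box. The claim follows from (F2).

Inside slot $e$, the successors satisfying (b) form a set outside $\mathcal J_r^{(n)}$. Condition (a) only requires avoiding a set in $k\mathcal I_y$ above each relevant free leaf $y$. The claim follows from the definition of $\mathcal J^{(n)}$.

Thus $W\cap H$ is $k\mathcal J$-big above $q$. By (B1), it is not in $k\mathcal N_q$.

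For the last assertion, take $C_e=Q_{m_{e+1}}$, which is big by Lemma 3. ∎

The next two lemmas hold for arbitrary families $\mathcal N_q$.

**Lemma 6 (Decision).** Suppose $\mathcal A$ has rank $j+1$ and $\mathcal A\Vdash^q_{j+1}W_0\cup W_1$. Then some $\mathcal B\supseteq\mathcal A$ of rank $j$ satisfies $\mathcal B\Vdash_j^qW_0$ or $\mathcal B\Vdash_j^qW_1$.

*Proof.* Put $k=\kappa_j$. The system $k\mathcal A$ has rank $j$. If $k\mathcal A\Vdash^q_jW_0$, we are done.

Otherwise there is a box $H$ at $q$, given by sets $X_x\notin k\mathcal A_x$, with $W_0\cap H\in k\mathcal N_q$. Put $\mathcal B_x=\{X:X\cap X_x\in\mathcal A_x\}$ at the free leaves of $q$, and $\mathcal B_x=\mathcal A_x$ elsewhere. This system has rank $j$.

If $H'$ is a $\mathcal B$-box at $q$, then $H\cap H'$ is an $\mathcal A$-box. So $(W_0\cup W_1)\cap H\cap H'\notin2k\mathcal N_q$. Therefore $W_1\cap H'\notin k\mathcal N_q$. ∎

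**Lemma 7 (Common leaf).** Let $f$ be a partial function from $Q_N$ to a nonempty finite set $Z$. Suppose that, for all $q\in Q_n$ and $z\in Z$, the extensions of $q$ in $f^{-1}(z)$ form a set in $\mathcal N_q$.

If $Q_N$ is $(j+w_n)$-dense, then there is a $j$-dense $W$ such that, for each $z$, the set
$$\{r{\restriction}n:r\in W,\ f(r)=z\}$$
is empty or has a leaf common to all its members.

*Proof.* Write $h=h_n$, $v=v_n$ and $c=(v+1)h+1$. Since $w_n=2^hc$, it suffices to prove the following statement and apply it to each $G$ in turn.

> Let $W$ be $(j+c)$-dense, and let $G\subseteq Q_n$ be nonempty with no common leaf. There is a $j$-dense $W'\subseteq W$ such that no value is taken by $f$ on $W'$ above every member of $G$.

Note that $|G|\ge2$. Let $\mathcal A$ witness the density of $W$. All systems in this proof are required to contain $\mathcal A$. For $U\subseteq Z$, put
$$W_U=\{r\in W:f(r)\in U\text{ or }f(r)\text{ is undefined}\}.$$
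Say that $q$ *accepts* $U$ under $\mathcal B$ if $\mathcal B\Vdash_j^qW_U$. Say that $\mathcal B$ *elects* $U$ if every $q\in G$ accepts $U$ under $\mathcal B$.

Suppose that, under some system of rank $j$, distinct $q,q'\in G$ accept disjoint sets $U,U'$. Delete from $W$ the extensions of $q$ outside $W_U$ and the extensions of $q'$ outside $W_{U'}$. The result is the required $W'$. So assume, for a contradiction:

$(*)$ Under a system of rank $j$, distinct members of $G$ never accept disjoint sets.

*Step 1. Let $U,U'$ be disjoint, with union omitting at most one element of $Z$. If $\mathcal B$ has rank $i+h$, where $j\le i\le j+vh$, then some $\mathcal B'\supseteq\mathcal B$ of rank $i$ elects $U$ or $U'$.*

The set $W\setminus(W_U\cup W_{U'})$ lies in one fibre of $f$. By the hypothesis on fibres, $\mathcal A\Vdash^q_{j+c-1}W_U\cup W_{U'}$ for all $q$. Since $i+h\le j+c-1$, we can apply Lemma 6 successively to the members of $G$. Each then accepts $U$ or $U'$, and by $(*)$ their choices agree.

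Let $\mathcal U$ be the collection of sets elected by some system of rank $j+vh$.

*Step 2. A set and its complement cannot both belong to $\mathcal U$.*

Suppose $\mathcal B^0$ elects $U$ and $\mathcal C$ elects $Z\setminus U$, both with rank $j+vh$. List $V_n$ as $x_1,\dots,x_v$. We construct systems $\mathcal B^t$ of rank $j+(v-t)h$ that elect $U$ and contain $\mathcal C$ in the coordinates $x_1,\dots,x_t$.

Given $\mathcal B^{t-1}$, replace its coordinate at $x_t$ by $\mathcal C_{x_t}$. The result still has rank $j+(v-t+1)h$. Some $q\in G$ does not have $x_t$ as a leaf, and this $q$ still accepts $U$. Step 1 gives an enlargement $\mathcal B^t$ that elects $U$ or $Z\setminus U$. By $(*)$, it elects $U$.

Finally, $\mathcal B^v\supseteq\mathcal C$ has rank $j$ and elects both sets. This contradicts $(*)$.

*Step 3.* We have $Z\in\mathcal U$. Choose $U\in\mathcal U$ minimal under inclusion. By Step 2, $U$ is nonempty, so pick $z\in U$. Step 1, applied to $\mathcal A$, puts $U\setminus\{z\}$ or $Z\setminus U$ in $\mathcal U$. The first contradicts minimality, and the second contradicts Step 2. ∎

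## 5. Four ways to extend a condition

Throughout this section, $(P;\pi_1,\dots,\pi_t)$ is a condition.

### Deciding totality

**Proposition 8.** Let $(U_i)$ be uniformly effectively open subsets of $\mathbb T$. Some refinement of $P$ is either disjoint from some $U_i$ or contained in every $U_i$.

*Proof.* Put $O_i=(\mathbb T\setminus P)\cup U_i$. Suppose that, for some $i$ and $n$, the set $O_i$ is $\mathcal J^{(n)}$-small above some history. Then $P\setminus U_i$ is a refinement, by Lemma 3.

Otherwise, fix $i$ and a checkpoint $n$ with $g(n)\ge2$. We can successively choose checkpoints $m_{e+1}$ and big sets $C_e$ as in Lemma 5, with $[C_e]\subseteq O_i$. Taking $[W]=\bigcup_e[C_e]$ gives a $(g(n)-1)w_n$-dense set with $P\cap[W]\subseteq U_i$. This inclusion is a c.e. property, so Lemma 4 applies. ∎

### Computing vertices

**Proposition 9.** Let $\Phi$ be a $\{0,1\}$-valued functional that is total on $P$. There is a refinement $P'$ such that one of the following holds.

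1. $\Phi$ is constant on $P'$, with computable value.
2. A single procedure computes from $\Phi^A$, for every $A\in P'$, an infinite sequence of vertices of $A$ of increasing levels.

*Proof.* For $z\in2^\omega$, let $P_z=\{A\in P:\Phi^A=z\}$. Its complement $O_z$ in $\mathbb T$ is open.

*Case 1: for some $n$, $q$ and $z$, the set $O_z$ is $\mathcal J^{(n)}$-small above $q$.*

Fix $n$ and $q$. The set of such $z$ is a $\Pi^0_1$ class: it consists of those $z$ that lie in $\Phi(P\cap C)$ for every clopen $C$ that is $\mathcal J^{(n)}$-big above $q$.

This class has only one member. Indeed, for $z\neq z'$ we have $O_z\cup O_{z'}=\mathbb T$, which is $2\mathcal J^{(n)}$-big by Lemma 3, and (B1) applies. Hence $z$ is computable. So $P_z$ is a $\Pi^0_1$ class, and it is a refinement by Lemma 3.

*Case 2: otherwise.*

Fix $n$ with $g(n)\ge2$, and take $j,k,s$ as in Lemma 5. By (B2), each intersection $O_{z_1}\cap\dots\cap O_{z_k}$ is $\mathcal J^{(n)}$-big above every history at a checkpoint $\ge n$.

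We choose slots that work for all tuples $(z_1,\dots,z_k)$ at once. Given $m_e$ and a tuple, choose a clopen $C\subseteq\bigcap_iO_{z_i}$ that is $\mathcal J^{(n)}$-big above every member of $Q_{m_e}$. The compact set $\Phi(P\cap C)$ omits every $z_i$. So for some $\ell$,
$$\Phi^A{\restriction}\ell\notin\{z_1{\restriction}\ell,\dots,z_k{\restriction}\ell\}\qquad\text{for all }A\in P\cap C.$$
The same pair $(C,\ell)$ works for a neighbourhood of the tuple. By compactness of $(2^\omega)^k$, finitely many pairs suffice. Let $m_{e+1}>m_e$ be a checkpoint at which all these sets $C$ are determined.

After choosing all $s$ slots, let $\ell$ be the largest length used. Choose a checkpoint $N\ge m_s$ such that $A{\restriction}N$ determines $\Phi^A{\restriction}\ell$ for $A\in P$. For $r\in Q_N$, let $f(r)$ be this string if $P$ meets $[r]$. Otherwise leave $f(r)$ undefined.

By Lemma 5, there is one system $\mathcal A$ via which the complement of the union of any $k$ fibres of $f$ is $j$-dense.

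Let $\mathcal N'_q$ consist of the sets of level-$N$ extensions of $q$ that lie in $\mathcal N_q$ after one fibre of $f$ is removed. By the preceding paragraph, no $\mathcal A$-box at $q$ lies in $k\mathcal N'_q$. So $Q_N$ is $j$-dense with respect to $\mathcal N'$.

Apply Lemma 7 with $\mathcal N'$. We obtain a set $W$ that is $(j-w_n)$-dense for $\mathcal N'$, and hence for $\mathcal N$. For every nonempty $G\subseteq Q_n$ with no common leaf,
$$\bigcap_{q\in G}\Phi(P\cap[W]\cap[q])=\emptyset.\tag{2}$$
This is a c.e. property of $W$, and $j-w_n=(g(n)-2)w_n$. Lemma 4 now gives computable sequences $n_i$ and $W_i$, and a refinement $P'$.

Let $A\in P'$. With oracle $\Phi^A$, enumerate those $q\in Q_{n_i}$ for which $\Phi^A\notin\Phi(P\cap[W_i]\cap[q])$. The history $A{\restriction}n_i$ is never enumerated. By (2), at some finite stage the histories not yet enumerated have a common leaf. Output that leaf. It is a vertex of $A$ of level $n_i$. ∎

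### Coding into one more path

**Proposition 10.** Let $\pi$ be a functional and $n^*$ a level. Suppose that, for all $A\in P$, $\pi^A$ is a path of $A$ and $\pi^A{\restriction}n^*\ne\pi_i^A{\restriction}n^*$ for all $i\le t$. Then $(P';\pi_1,\dots,\pi_t,\pi)$ is a condition for some $P'\subseteq P$.

*Proof.* We first arrange that $A{\restriction}n$ determines $\pi^A{\restriction}n$ at each checkpoint.

Let $g(n)\ge2$. By Lemma 5 and compactness, choose $N$ such that $Q_N$ is $(g(n)-1)w_n$-dense and $A{\restriction}N$ determines $\pi^A{\restriction}n$ on $P$. Colour $r\in Q_N$ by this vertex. If $P$ misses $[r]$, use any leaf of $r{\restriction}n$.

For each $q\in Q_n$, at most $v_n$ applications of Lemma 6 select a single colour $d(q)$ among the leaves of $q$. Since $h_nv_n\le w_n$, the set $W$ of histories $r$ with colour $d(r{\restriction}n)$ is $(g(n)-2)w_n$-dense. The statement "$\pi^A{\restriction}n=d(A{\restriction}n)$ for all $A\in P\cap[W]$" is c.e. in $W$ and $d$.

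By Lemma 4, we may therefore refine $P$ and assume that there is a computable choice of leaves $d$ with
$$\pi^A{\restriction}n=d(A{\restriction}n)\qquad\text{for all }A\in P\text{ and all checkpoints }n.$$
Discarding finitely many checkpoints, assume also that all checkpoints are at least $n^*$, that $g\ge1$, and that a witness $R$ for $P$ meets the first checkpoint.

Call a history $q$ at a checkpoint *active* if the vertices $d(q{\restriction}m)$, for checkpoints $m$ up to and including its level, form a chain and are free in their respective histories. For $A\in P$, every truncation at a checkpoint is active.

For each vertex $x$ at a checkpoint $n$, computably choose pairwise disjoint sets $X_q\subseteq S(x)$ outside $\mathcal I_x$, one for each active $q$ with $d(q)=x$.

To see that this is possible, suppose such a $q$ exists. Every singleton belongs to $\mathcal I_x$, since otherwise it would give an empty box at $q$. So a minimal set outside $\mathcal I_x$ belongs to $2\mathcal I_x$. By (F1), $S(x)\notin2h_n\mathcal I_x$. We can therefore choose $h_n$ disjoint minimal sets successively.

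Now mark $d(q)$ in every active $q$. Leaves above free leaves remain free, by the definition of active. For active $q$, let $H_q$ be the set of successors whose leaves above $d(q)$ all lie in $X_q$. For other $q$, let $H_q=S(q)$. Put
$$\mathcal J'_q=\{M:M\cap H_q\in\mathcal J_q\}.$$
The intersection of a new box with $H_q$ is an old box. So these data, with the same $\mathcal I$ and $g$, form a frame.

Let $P'$ consist of those $A\in P$ with $A{\restriction}n^+\in H_{A\restriction n}$ at every checkpoint. The members of $R$ that obey these restrictions up to their own level witness that $P'$ is positive for the new frame.

Finally, let $A\in P'$ and let $n$ be a checkpoint. Then $A{\restriction}n$ is the unique active $q$ with $d(q)=\pi^A{\restriction}n$ and $\pi^A{\restriction}n^+\in X_q$. Hence $\pi^A$ computes $A$. ∎

### Diagonalizing on the free cones

**Proposition 11.** Let $\Psi$ be a functional and $n^*$ a level. There is a refinement $P'$ such that, if $A\in P'$ and $\xi$ is a path of $A$ with $\Psi^\xi=A$, then $\xi{\restriction}n^*=\pi_i^A{\restriction}n^*$ for some $i\le t$.

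*Proof.* Let $R$ be a witness for $P$. Choose $q\in R$ at a checkpoint $n\ge n^*$ with $g(n)\ge1$, and put $m=n^+$. For $r\in Q_m$, let
$$O_r=\{\xi\in\mathbb X:\Psi^\xi(m)\!\downarrow\,=r\}.$$
These open sets are pairwise disjoint. For each $y\in V_m$, choose $p(y)\in Q_m$ such that $O_{p(y)}$ is $\mathcal I$-big above $y$, if there is one.

Whenever $y$ is a leaf of $p(y)$, draw an edge from $y$ to its sibling in $p(y)$. Each vertex has at most one outgoing edge. So every nonempty subgraph has a vertex of degree at most two, and the graph has a proper 3-colouring.

By (F1), each free leaf $x$ of $q$ has a monochromatic set of successors outside $\mathcal I_x$. Choose $r\in R$ in the resulting box. Let $F$ be the set of leaves of $r$ above free leaves of $q$. Each $y\in F$ has the same colour as its sibling in $r$. Therefore $p(y)$ is undefined or different from $r$.

For $y\in F$ with $p(y)$ defined, choose a clopen $C_y\subseteq O_{p(y)}$ that is big above $y$. Let $N\ge m$ be a checkpoint at which all these sets are determined. Call a vertex $u$ at a checkpoint, extending $y\in F$, *safe* if either:

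- $p(y)$ is defined and $C_y$ is big above $u$; or
- $p(y)$ is undefined and $O_r$ is small above $u$.

Every member of $F$ is safe. The safe successors of a safe $u$ form a set outside $\mathcal I_u$; in the second case this uses (F1). Repeated use of (F2) therefore gives $r'\in R\cap Q_N$, extending $r$, whose leaves above $F$ are all safe.

Let $R'$ consist of the members of $R$ that extend $r'$ and whose leaves above $F$ are all safe. From level $N$ onward, the unsafe successors of a safe $u$ form a set in $\mathcal I_u$. So for each $q'\in R'$ we have $S(q')\setminus R'\in\mathcal J^{(n)}_{q'}$.

Define the $\Pi^0_1$ class
$$P'=\{A\in P\cap[r']:\text{no path of }A\text{ through }F\text{ lies in }O_r\}.$$
No safe vertex $u$ of level at least $N$ has $[u]\subseteq O_r$. Hence each member of $R'$ extends through $R'$ to a tree in $P'$. By Lemma 3, $P'$ is a refinement.

Suppose $A\in P'$ and a path $\xi$ of $A$ satisfies $\Psi^\xi=A$. Then $\xi\in O_r$, so $\xi$ does not pass through $F$. Thus $\xi{\restriction}n$ is a marked leaf of $q$, and so it equals some $\pi_i^A{\restriction}n$. ∎

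## 6. Proof of Theorem 1

Let $(\Phi_s)$ list the Turing functionals. We build conditions $(P_s;\Pi_s)$ with decreasing classes $P_s$ and increasing finite lists $\Pi_s$, together with levels $n_0<n_1<\cdots$. Start with $\mathbb T$ and the empty list. Stage $s$ has three parts.

**Part A: minimality.** By Proposition 8, refine so that $\Phi_s$ is partial on every member of the class or total on every member. In the first case, Part A ends.

In the second case, effective compactness gives a computable bound on $\Phi_s^A$. Apply Proposition 9 to $\Phi=\min(\Phi_s,1)$. If $\Phi$ becomes constant and computable, Part A ends.

Otherwise, let $D^A$ be the set of initial segments of the vertices produced by that proposition. For $A$ in the current class, $D^A$ is an infinite subtree of $A$, uniformly c.e. in $\Phi^A$. Apply Proposition 8 to the effectively open sets
$$U_i=\{A:D^A\text{ contains two siblings of level}>i\}.$$
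If the refinement lies in every $U_i$, then $\Phi^A\ge_TA$ by (1), and Part A ends.

Suppose instead that the refinement is disjoint from $U_m$. For each $x\in V_m$ in turn, apply Proposition 8 to the sets
$$\{A:D^A\text{ contains an extension of }x\text{ of level}\ge i\},\qquad i\in\omega.$$
Conditions are nonempty and $D^A$ is infinite. So for some $x$, the refinement lies in all of these sets. The extensions of $x$ in $D^A$ then form an infinite chain. Their union is a path $\pi^A$ of $A$, uniformly computable from $\Phi^A$.

Apply Proposition 8 once more, to the single open set of those $A$ for which $\pi^A$ has a convergent disagreement with $\rho^A$ for every $\rho\in\Pi_s$.

- If the refinement is disjoint from this set, then $\pi^A$ is one of the listed paths. So $\Phi^A\ge_TA$.
- Otherwise, compactness gives a level $n^*$ satisfying the hypothesis of Proposition 10. We call $\pi$ *pending*.

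**Part B: diagonalization.** Choose $n_s$ larger than all earlier $n_e$, and at least $n^*$ if a functional is pending. Apply Proposition 11, with level $n_s$, to each of $\Phi_0,\dots,\Phi_s$.

**Part C: coding.** If $\pi$ is pending, add it to the list by Proposition 10. Then $\Phi^A\ge_T\pi^A\ge_TA$ on the resulting class.

This completes stage $s$. By compactness, choose $A\in\bigcap_sP_s$.

**Verification of (2).** Suppose $\xi$ is a path of $A$ and $\Phi_e^\xi=A$. By Part B, for every $s\ge e$,
$$\xi{\restriction}n_s=\rho^A{\restriction}n_s\quad\text{for some }\rho\in\Pi_s.\tag{3}$$
If $\pi$ is added at a stage $s\ge e$, then $\pi^A{\restriction}n_s$ differs from $\rho^A{\restriction}n_s$ for every $\rho\in\Pi_s$. By (3), it also differs from $\xi{\restriction}n_s$. So $\pi$ cannot witness (3) at any later stage.

Consequently, (3) is always witnessed by a member of the fixed finite list $\Pi_e$. Hence $\xi=\rho^A$ for some $\rho\in\Pi_e$. There are finitely many such paths, and each is computable from $A$.

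**Verification of (1).** The tree $A$ has uncountably many paths, and only countably many of them compute $A$. So $A$ is not computable. Parts A and C ensure that every $A$-computable set is computable or computes $A$. Thus $A$ has minimal degree. Part A also ensures that every $A$-computable function has a computable bound, so this degree is hyperimmune-free. ∎

## References

[BL] G. Barmpalias and A. E. M. Lewis, *Measure and cupping in the Turing degrees*, Proc. Amer. Math. Soc. 140 (2012), 3607–3622.

[DJS] R. Downey, C. G. Jockusch and M. Stob, *Array nonrecursive degrees and genericity*, London Math. Soc. Lecture Note Ser. 224 (1996), 93–104.

[I] S. Ishmukhametov, *Weak recursive degrees and a problem of Spector*, in Recursion Theory and Complexity, de Gruyter, 1999.

[KL] M. Kumabe and A. E. M. Lewis, *A fixed-point-free minimal degree*, J. London Math. Soc. 80 (2009).

[KM] M. Khan and J. S. Miller, *Forcing with bushy trees*, Bull. Symbolic Logic 23 (2017); arXiv:1503.08870.

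[KS] A. Kirman and D. Sondermann, *Arrow's theorem, many agents, and invisible dictators*, J. Economic Theory 5 (1972).

[L1] A. E. M. Lewis, *$\Pi^0_1$ classes, strong minimal covers and hyperimmune-free degrees*, Bull. London Math. Soc. 39 (2007); arXiv:0711.0287.

[L2] A. E. M. Lewis, *On a question of Slaman and Groszek*, Proc. Amer. Math. Soc. 136 (2008), 3663–3668.

[Liu] L. Liu, *Coding power of diagonally non computable functions*, arXiv:2612.10667 (2026).

[MRS] A. Marks, D. Rossegger and T. Slaman, *Hausdorff dimension and countable Borel equivalence relations*, arXiv preprint, October 2024.

[RS] A. Rosłanowski and S. Shelah, *Norms on possibilities I: forcing with trees and creatures*, Mem. Amer. Math. Soc. 141 (1999).
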